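\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbf E}
\newcommand{\pE}{\widetilde{\mathbf E}}
\newcommand{\one}{\mathbf 1}
\newcommand{\W}{\mathcal W}
\newcommand{\KK}{\mathcal K}
\newcommand{\dd}{\mathsf d}
\newcommand{\val}{\mathsf{val}}
\newcommand{\Pot}{\mathsf{Pot}}
\newcommand{\Err}{\mathsf{Err}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\csp}{\textsc{Max}-$w$-CSP$_q$}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\avg}{avg}

\title{Sharp Approximation Ratios for\\ Simultaneous Constraint Satisfaction Problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

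\begin{document}
\maketitle

\begin{abstract}
How much of the approximation ratio is lost when one assignment must serve $k$ instances of \textsc{Max-CSP} at once? For arity $w$ and alphabet size $q$, Bhangale, Kopparty and Sachdeva obtained the Pareto ratio $q/q^w$, in time $2^{\tilde O(k^4)}$ times a polynomial.

We improve this ratio for every $q,w\ge2$, with a deterministic algorithm whose dependence on $k$ is $2^{O(k)}$. For all but finitely many pairs $(q,w)$ with $q\ge3$, our ratio is at least $(w(q-1)+1)/q^w$. For infinitely many of these pairs any larger ratio is NP-hard even when $k=1$, so there nothing at all is lost. For Boolean variables we obtain $(w+1-o(1))/2^w$. For all $q$ and $w$, we gain a factor $\Omega(w+w^2\log(1+q/w^2))$ over the previous ratio.
\end{abstract}

\section{Introduction}

An instance $\W$ of \csp\ is a weighted collection of constraints of arity at most $w$ on a set $V$ of $n$ variables with values in $[q]$. We write $\val(f,\W)$ for the weight satisfied by an assignment $f:V\to[q]$. In the \emph{$k$-fold simultaneous} problem, the input consists of instances $\W_1,\dots,\W_k$ on $V$ and targets $c_1,\dots,c_k$. We are promised that some $f^\star$ has $\val(f^\star,\W_\ell)\ge c_\ell$ for all $\ell$. An \emph{$\alpha$-Pareto approximation} is an assignment $f$ with $\val(f,\W_\ell)\ge\alpha c_\ell$ for all $\ell$. No additive error is allowed, however small the targets are.

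Bhangale, Kopparty and Sachdeva~\cite{BKS} introduced this problem. Their main theorem gives a $(q^{1-w}-\eps)$-Pareto approximation in randomized time $2^{O((k^4/\eps^2)\log(k/\eps))}\poly(n)$. The ratio $q^{1-w}$ is that of Trevisan's LP rounding~\cite{Tre}. For a single instance, semidefinite programming does better by an unbounded factor. It was asked in~\cite{BKS} whether SDPs can be used for simultaneous CSPs, and what the best Pareto ratio is. For \csp\ we answer the first question for all $q,w\ge2$, and the second for infinitely many pairs $(q,w)$.

\subsection{Observations about shared randomness}

A rounding algorithm that is good for each instance in expectation can be useless here. Suppose that $\W_1$ asks for every variable to be $1$ and $\W_2$ asks for every variable to be $2$. A fair coin toss between the two constant assignments gives each instance expected value $1/2$, and always leaves one of them with value $0$.

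The usual SDP algorithms for \csp\ make global random choices of this kind. Many toss a coin between two rounding procedures. Even plain hyperplane rounding makes one: the component of the Gaussian vector along the SDP vector for the constant $1$ pushes all variables towards, or all against, their SDP biases. Conditioning the SDP solution does not remove this component.

We therefore use only \emph{local rules} (Definition~\ref{def:rule}). Under such a rule, a variable sees its own marginal distribution and its own coordinates of a Gaussian vector whose covariance is the \emph{centered} covariance of the SDP solution. There is no other shared randomness.

\subsection{Results}

Throughout, $N$ is the length of the input, logarithms are natural, and
\[ D=w(q-1)+1 .\]

\begin{theorem}\label{thm:main}
For all $q,w\ge2$ there is a number $\alpha(q,w)$ such that, for every fixed $\eps>0$, $k$-fold simultaneous \csp\ has a deterministic $(\alpha(q,w)-\eps)$-Pareto approximation algorithm running in time $2^{O(k)}\poly(N)$. It satisfies the following bounds, where $C_0$ is an absolute constant.
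\begin{enumerate}
\item If $q\ge3$ and $w\ge C_0\log q$, then $\alpha(q,w)\ge \dfrac{w(q-1)+1}{q^w}$.
\item As $w\to\infty$, $\alpha(2,w)\ge\dfrac{w+1-o(1)}{2^w}$.
\item For all $q,w\ge2$, $\alpha(q,w)\ge\dfrac{w(w-1)\log(1+q/w^2)}{56\,q^{w-1}}$.
\item For all $q,w\ge2$, $\alpha(q,w)>q^{1-w}$.
\end{enumerate}
\end{theorem}

The constants in the running time depend on $q,w,\eps$. The time is polynomial for $k=O(\log n)$, compared with $k=\tilde O(\log^{1/4}n)$ in~\cite{BKS}. Combining the four bounds with known hardness results for $k=1$ gives the following (see Appendix~\ref{app:hard}).

\begin{corollary}\label{cor:main}
We have $\alpha(q,w)\ge D/q^w$ for all but finitely many pairs $(q,w)$ with $q\ge3$. For all $q,w\ge2$ we have $\alpha(q,w)=\Omega\big((w+w^2\log(1+q/w^2))/q^{w-1}\big)$. Moreover:
\begin{enumerate}
\item Let $q\ge3$ be a prime power and $w=(q^j-1)/(q-1)$ with $j\ge2$. With finitely many exceptions $(q,j)$, the approximation threshold is exactly $D/q^w$ for every $1\le k=O(\log n)$. That is, every smaller ratio is achievable in polynomial time, and every larger ratio is NP-hard.
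\item It is NP-hard to beat $\alpha(q,w)$ by more than an absolute constant factor if $w\ge q$, or if $q$ is a prime power and $w\ge\sqrt q$.
\item For all $q$, it is NP-hard to beat $\alpha(q,w)$ by more than a factor depending only on $w$.
\end{enumerate}
\end{corollary}

\subsection{Our techniques}

\paragraph{From expectations to one assignment.}
Theorem~\ref{thm:transfer} says that whatever ratio a local rule achieves in expectation can be achieved for all $k$ instances together. There are three steps. First, LP duality lets us branch on $O(k)$ variables and replace each instance by a sub-instance whose total weight is a bounded multiple of its target. Second, $O(k)$ three-way guesses about $f^\star$ produce an SDP solution whose covariance, weighted by degrees, has small operator norm.

At this point each instance would fail with small constant probability under random rounding, which is too large for a union bound. So, third, we do not sample the Gaussian vector. We shrink its distribution to a point deterministically, keeping all $k$ expectations nearly fixed. A dimension count in the style of Beck and Fiala~\cite{BF} shows that there is always a direction in which to move.

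\paragraph{Designing the rules.}
Our main rules are softmax functions. For large alphabets, a change of measure and Jensen's inequality suffice. For the exact ratio $D/q^w$ no error can be tolerated when the marginals are uniform. We prescribe the Gaussian mass and barycenter of each label exactly, and apply a form of the Gaussian correlation inequality. The losses at non-uniform marginals are paid for by a strict contraction of relative entropy, which is available when $q\ge3$.

\subsection{Related Work}

We know of no published improvement of the main theorem of~\cite{BKS} for general \csp; its ratio and its range of $k$ still appear in the recent application~\cite{GS26}. Simultaneous \textsc{Max-SAT} was studied in~\cite{GRW,BKS}. For simultaneous \textsc{Max-Cut} with constant $k$, the ratio $0.8780$ is achieved in~\cite{BKKST}; see~\cite{BK} for hardness. That algorithm builds on Raghavendra and Tan~\cite{RT}, from whom we take the idea of rounding a weakly correlated SDP solution using only its marginals and centered vectors. Correlation is usually reduced by conditioning in an SDP hierarchy~\cite{BRS,RT,GS12}. We use a log-determinant potential instead, in the spirit of volumetric cutting-plane methods~\cite{Vai}. Branching on heavy variables comes from~\cite{BKS}. Our third step is related to discrepancy walks~\cite{LM}, stochastic localization~\cite{Eld}, and Brownian rounding under side constraints~\cite{ABG}.

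For a single Boolean instance, the ratio $\Omega(w/2^w)$ is due to Charikar, Makarychev and Makarychev~\cite{CMM}. Recently Y.~Makarychev~\cite{Mak} obtained $(1-o(1))w/2^w$, and Bakshi~\cite{Bak} obtained $w/2^w$ for $w\ge10$. Beating $(w+1)/2^w$ is Unique-Games hard for odd $w$~\cite{DM}, so Theorem~\ref{thm:main}(2) is then tight up to the $o(1)$ term. For larger alphabets, the ratios $\Omega(w/q^{w-1})$ for $w=\Omega(\log q)$~\cite{MM} and $\Omega(\log q/q^{w-1})$~\cite{KKT,MNT} are known. Our Lemma~\ref{lem:gauss} is a multidimensional version of the variational bound used by Mulgund~\cite{Mul} and Bakshi~\cite{Bak}. That bound belongs to the family of centered Gaussian correlation inequalities~\cite{Roy,NT}, and the idea of applying it to conjunctions is from~\cite{Bak}.

\subsection{Discussion}

Our results leave the following open.
\begin{enumerate}
\item Is the simultaneous threshold of \csp\ equal to the single-instance threshold for every $q$ and $w$? We prove this only in the cases of Corollary~\ref{cor:main}(1). We have not computed $C_0$, and we do not remove the $o(1)$ for $q=2$. For small pairs such as $q=w=2$ our improvement is not quantified.
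\item Can the dependence on $k$ be made $2^{o(k)}$? Any positive ratio decides satisfiability of CNF formulas with $k$ clauses~\cite{BKS}, so it cannot be polynomial unless $\mathrm P=\mathrm{NP}$. The lower bound of~\cite{BKS} for $k=\omega(\log n)$ assumes the Exponential Time Hypothesis, of which refutations have been announced~\cite{Ant,OAI}. We therefore do not claim that our running time is optimal. Unlike~\cite{BKS}, we do not track its dependence on $\eps$.
\end{enumerate}

\subsection{Organization of this paper}

Section~\ref{sec:notation} defines local rules, and Section~\ref{sec:alg} turns any local rule into a simultaneous algorithm. Section~\ref{sec:alphabet} constructs the rules for parts 3 and 4 of Theorem~\ref{thm:main}, and Section~\ref{sec:arity} those for parts 1 and 2. The appendices contain the proofs of Lemma~\ref{lem:gauss} and Corollary~\ref{cor:main}, and deal with numerical precision.

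\section{Notation for the main algorithm}\label{sec:notation}

A \emph{term} is a conjunction $(v_1=a_1)\wedge\dots\wedge(v_w=a_w)$ on distinct variables. As in~\cite{Tre}, we pad each constraint to $w$ variables and replace it by one term, of the same weight, for each satisfying assignment. This preserves all values. We discard instances with $c_\ell=0$ and rescale the others so that $c_\ell=1$. The total weight of an instance may now be very large.

Given a partial assignment $\rho$, a variable is \emph{free} if $\rho$ does not assign it. A term is \emph{live} if $\rho$ falsifies none of its literals. In particular, terms already satisfied by $\rho$ are live.

Let $\Delta_q$ be the set of distributions on $[q]$. For a distribution $\nu$ on $[q]^w$, let $\mu_i\in\Delta_q$ be its $i$th marginal and $\one_{i,b}$ the indicator that coordinate $i$ equals $b$. Let $H$ be the Euclidean space of mean-zero functions in $L^2(\nu)$, and $g$ a standard Gaussian vector in $H$. Put
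\[ \xi_{i,b}=\langle g,\one_{i,b}-\mu_{i,b}\rangle,\qquad \xi_i=(\xi_{i,b})_{b\in[q]} .\]
Thus $\xi$ is a centered Gaussian vector with the same covariance as the indicators. We write $\E$ for Gaussian expectations and $\E_\nu$ for expectations under $\nu$.

\begin{definition}\label{def:rule}
A \emph{local rule} is a continuous map $P:\Delta_q\times\R^q\to\Delta_q$. It \emph{has ratio $\alpha$} if for every distribution $\nu$ on $[q]^w$ and every $\mathbf a=(a_1,\dots,a_w)\in[q]^w$,
\[ \E\prod_{i=1}^wP_{a_i}(\mu_i,\xi_i)\ \ge\ \alpha\,\nu(\mathbf a). \]
\end{definition}

\section{Simultaneous \csp}\label{sec:alg}

\begin{theorem}\label{thm:transfer}
If some local rule has ratio $\alpha$, then for every fixed $\eps>0$, $k$-fold simultaneous \csp\ has a deterministic $(\alpha-\eps)$-Pareto approximation algorithm running in time $2^{O(k)}\poly(N)$.
\end{theorem}

Theorem~\ref{thm:main} follows from this and Lemmas~\ref{lem:alphabet}, \ref{lem:strict} and~\ref{lem:arity}, taking $\alpha(q,w)$ to be the supremum of the ratios of local rules. We describe the algorithm in real arithmetic; see Appendix~\ref{app:prec} for finite precision.

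\subsection{Bounding the weights}

\begin{lemma}\label{lem:branch}
Let $K\ge1$ and $\delta>0$ be constants, and $K'=2(w+1)K$. In time $2^{O(k)}\poly(N)$ we can list partial assignments such that every assignment extends one of them. For each listed $\rho$ we also obtain weights $0\le\W'_\ell\le\W_\ell$, supported on live terms, such that:
\begin{enumerate}
\item each $\W'_\ell$ has total weight at most $K'$;
\item each free variable $v$ has $d_v:=\sum_\ell\sum_{C\ni v}\W'_\ell(C)\le2\delta$;
\item each $\ell$ is either \emph{complete}, meaning that $\W'_\ell=\W_\ell$ on live terms, or \emph{rich}, meaning that $\W'_\ell$ has total weight $K$.
\end{enumerate}
\end{lemma}

\begin{proof}
We grow a search tree. A node carries a partial assignment $\rho$ and levels $j_\ell\in\{0,\dots,w+1\}$. At the root $\rho$ is empty and all levels are $0$. We maintain the invariant
\begin{equation}\label{eq:inv}
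\text{the live terms with more than $w-j_\ell$ free variables have $\W_\ell$-weight at most $2Kj_\ell$.}
\end{equation}
Extending $\rho$ preserves it. Let $U=\{\ell:j_\ell\le w\}$. An instance outside $U$ has live weight at most $K'$. Below, $C$ ranges over live terms and $v$ over free variables. We apply the first case that holds.

\emph{Case 1: some $v$ has $\sum_{\ell\notin U}\sum_{C\ni v}\W_\ell(C)>\delta$.} Branch on the value of $v$.

\emph{Case 2: the following system in the unknowns $y_{\ell,C}$, $\ell\in U$, is feasible:}
\[ 0\le y_{\ell,C}\le\W_\ell(C),\qquad \sum_Cy_{\ell,C}\ge K\ \ \forall \ell\in U,\qquad \sum_{\ell\in U}\sum_{C\ni v}y_{\ell,C}\le\delta\ \ \forall v. \]
Then the node is a leaf. Instances outside $U$ are complete. For $\ell\in U$, let $\W'_\ell$ be $y_{\ell,\cdot}$ scaled down to total weight $K$. All three properties hold.

\emph{Case 3: the system is infeasible.} LP duality gives $a_\ell,b_v\ge0$ with
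\[ \sum_{\ell\in U}\sum_C\W_\ell(C)\Big(a_\ell-\sum_{v\in C}b_v\Big)_++\delta\sum_vb_v<K\sum_{\ell\in U}a_\ell. \]
For $t>0$ let $L_t=\{\ell\in U:a_\ell>t\}$ and $S_t=\{v:wb_v>t\}$. The set of $t$ with $\ell\in L_t$ and $C\cap S_t=\emptyset$ has length $(a_\ell-w\max_{v\in C}b_v)_+\le(a_\ell-\sum_{v\in C}b_v)_+$, where an empty maximum is $0$. Integrating over $t$, we see that some $t$ satisfies
\[ \sum_{\ell\in L_t}\ \sum_{C\cap S_t=\emptyset}\W_\ell(C)+\frac\delta w|S_t|<K|L_t|. \]
Let $L$ consist of those $\ell\in L_t$ whose inner sum is at most $2K$. Then $|L|>|L_t|/2$, so $L\neq\emptyset$ and $|S_t|\le2wK|L|/\delta$. Branch on all of $S_t$, and increase $j_\ell$ by one for $\ell\in L$. Every term meeting $S_t$ loses a free variable, so~\eqref{eq:inv} is preserved.

Along a path from the root, the sets $L$ have total size at most $(w+1)k$. So Case 3 occurs $O(k)$ times and assigns at most $wK'k/\delta$ variables. For Case 1, consider $\sum_{\ell\notin U}\sum_v\sum_{C\ni v}\W_\ell(C)$. It starts at $0$, rises by at most $wK'$ when an instance leaves $U$, never rises otherwise, and falls by more than $\delta$ in Case 1. So Case 1 also assigns at most $wK'k/\delta$ variables. The tree has size $2^{O(k)}$.
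\end{proof}

\subsection{SDP relaxations}

An \emph{SDP solution} consists of a distribution $\nu_T$ on $[q]^T$ for each $w$-subset $T\subseteq V$. These distributions must agree on common singletons and pairs. They then define an expectation $\pE$ on quadratic polynomials in the indicators $\one[f(v)=b]$, and we require $\pE X^2\ge0$ for every affine $X$. Let $\mu_v$ be the marginal of $v$, let $\Gamma\succeq0$ be the covariance matrix of the indicators, and let $z_C$ be the probability of the term $C$. The solutions form a convex set that contains every assignment.

Fix an output of Lemma~\ref{lem:branch}. Put $d_v=0$ for assigned variables, and let $\dd$ be the diagonal matrix with entry $d_v$ at $(v,b)$. Note that $\sum_vd_v\le wK'k$.

\begin{lemma}\label{lem:sdp}
If $f^\star$ extends $\rho$, then in time $2^{O(k)}\poly(N)$ we can find an SDP solution such that
\begin{equation}\label{eq:obj}
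\sum_C\W'_\ell(C)z_C\ge1-\eps\quad\text{for every complete $\ell$,}
\end{equation}
and $\dd^{1/2}\Gamma\dd^{1/2}\preceq2\delta I$.
\end{lemma}

\begin{proof}
Let $y_{v,b}=\sqrt{d_v/\delta}\,\one[f(v)=b]$. The covariance of $y$ is $\widehat\Gamma=\dd^{1/2}\Gamma\dd^{1/2}/\delta$. To each solution associate
\[ A=\begin{pmatrix}1&\pE y^{\mathsf T}\\ \pE y&I+\pE yy^{\mathsf T}\end{pmatrix},\qquad \Pot(A)=\log\det A=\log\det(I+\widehat\Gamma). \]
The matrix $A$ is affine in the solution, so $\Pot$ is concave. Also $0\le\Pot\le\tr\widehat\Gamma\le wK'k/\delta$.

We search a ternary tree of convex sets of solutions, whose root is defined by~\eqref{eq:obj}. At a node, find a solution $\pE$, with matrix $A$, whose potential is within $1/100$ of the maximum $\Pot^*$ over that node. If $\widehat\Gamma\preceq2I$, return it. Otherwise take a unit vector $e$ with $\lambda=e^{\mathsf T}\widehat\Gamma e\ge1$, and let $X=\langle e,y-\pE y\rangle$. The three children add, respectively, the following linear constraints on a solution $\pE'$:
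\[ \pE'X\ge0.49\sqrt\lambda,\qquad \pE'X\le-0.49\sqrt\lambda,\qquad \pE'X^2\le0.26\lambda. \]
The root contains $f^\star$, and if a node contains $f^\star$ then so does one of its children. So it suffices to show that the maximum potential drops by at least $1/100$ from a node to each child. The tree then has depth $O(k)$, and the branch containing $f^\star$ returns a solution.

Let $A'$ belong to a solution in a child. The vectors $p_0=(1,0)$ and $p_1=(-\langle e,\pE y\rangle,e)/\sqrt{1+\lambda}$ are orthonormal for the inner product given by $A$, whereas
\[ p_0^{\mathsf T}A'p_1=\frac{\pE'X}{\sqrt{1+\lambda}},\qquad p_1^{\mathsf T}A'p_1=\frac{1+\pE'X^2}{1+\lambda}. \]
Since $\lambda\ge1$, either the first number has absolute value above $1/3$ or the second is below $2/3$. So one of the eigenvalues $t_i$ of $A^{-1/2}A'A^{-1/2}$ lies outside $[2/3,4/3]$. Therefore
\[ \Pot\Big(\frac{A+A'}2\Big)-\frac{\Pot(A)+\Pot(A')}2=\sum_i\log\frac{1+t_i}{2\sqrt{t_i}}\ge\frac12\log\frac{49}{48}>\frac1{100}. \]
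The midpoint lies in the parent node, so $\Pot(A')\le2\Pot^*-\Pot(A)-2/100\le\Pot^*-1/100$.
\end{proof}

\subsection{Matching $k$ Gaussian expectations at one point}

Let $F_\ell=\sum_C\W'_\ell(C)\Psi_C$ for $\ell\in[k]$, where each $\W'_\ell\ge0$ has total weight at most $K'$. Assume that each $\Psi_C:\R^M\to[0,1]$ is an efficiently computable $C^3$ function of a set $I_C$ of at most $r$ coordinates, with partial derivatives of orders $1,2,3$ bounded by $B$. Here $K',r,B$ are constants. Put $d_{\ell,i}=\sum_{C:i\in I_C}\W'_\ell(C)$, so that $\sum_id_{\ell,i}\le rK'$. In this subsection $\dd$ is the diagonal matrix with entries $\sum_\ell d_{\ell,i}$.

\begin{lemma}\label{lem:walk}
Let $\theta\in(0,1)$ be a constant. Suppose that $\Sigma_0\succeq0$ has diagonal entries at most $1$ and $\dd^{1/2}\Sigma_0\dd^{1/2}\preceq\frac{\theta^3}4I$. In deterministic polynomial time we can find $x\in\R^M$ such that, for every $\ell$,
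\[ \big|F_\ell(x)-\E_{Z\sim\mathcal N(0,\Sigma_0)}F_\ell(Z)\big|\le(1+2Br^3K')\,\theta. \]
\end{lemma}

\begin{proof}
Let $\delta'=\theta^3/4$. We maintain a pair $(x,\Sigma)$, initially $(0,\Sigma_0)$, and write $E_\ell(x,\Sigma)$ for the mean of $F_\ell$ under $\mathcal N(x,\Sigma)$. Repeat the following steps.
\begin{enumerate}
\item \emph{Freeze} each unfrozen coordinate $i$ with $\Sigma_{ii}\le\theta^2$, by setting row and column $i$ of $\Sigma$ to zero.
\item Call $\ell$ \emph{active} if $\sum_{i\text{ unfrozen}}d_{\ell,i}>\theta$. If no $\ell$ is active, output $x$ and stop.
\item Find $u$ with $uu^{\mathsf T}\preceq\Sigma$ and $u^{\mathsf T}\dd u\ge\delta'/M$ that is orthogonal to $\nabla_xE_\ell(x,\Sigma)$ for all active $\ell$. Replace $(x,\Sigma)$ by $(x+\theta u,\ \Sigma-\theta^2uu^{\mathsf T})$.
\end{enumerate}
These steps preserve $\Sigma\succeq0$ and $\dd^{1/2}\Sigma\dd^{1/2}\preceq\delta'I$. They never increase a diagonal entry of $\Sigma$, and never move a frozen coordinate of $x$.

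\emph{The vector $u$ exists.} Suppose $m\ge1$ instances are active. Then $\tr(\dd\Sigma)\ge\theta^3m=4\delta'm$. The eigenvalues of $\Sigma^{1/2}\dd\Sigma^{1/2}$ are at most $\delta'$, and those below $\delta'/M$ sum to at most $\delta'$. Hence at least $4m-1>m$ of them are at least $\delta'/M$. The span of their eigenvectors contains a unit vector $e$ such that $u=\Sigma^{1/2}e$ is orthogonal to the $m$ gradients. This $u$ has the required properties. Step 3 lowers $\tr(\dd\Sigma)\le\delta'M$ by at least $\theta^2\delta'/M$, so it runs at most $M^2/\theta^2$ times.

\emph{The error in Step 3.} Fix an active $\ell$. Let $\varphi(t)=E_\ell(x+t\theta u,\Sigma-\theta^2uu^{\mathsf T})$, and let $G$ be a standard normal. The step changes $E_\ell$ from $\E\varphi(G)$ to $\varphi(1)$, and orthogonality says that $\E\varphi'(G)=0$. Since $|u_i|\le1$,
\[ |\varphi'''|\le B\theta^3\sum_C\W'_\ell(C)\Big(\sum_{i\in I_C}|u_i|\Big)^3\le Br^2\theta^3\sum_id_{\ell,i}u_i^2=:R. \]
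Taylor's theorem gives $|\varphi'(0)|\le R/2$. It also shows that $\varphi(1)-\E\varphi(G)$ differs from $\varphi'(0)$ by at most $(1+\E|G|^3)R/6\le R/2$, because the second-order terms cancel. So $E_\ell$ changes by at most $R$. Over the whole run, the values $\theta^2u_i^2$ sum to at most $(\Sigma_0)_{ii}\le1$. Thus, while $\ell$ is active, Step 3 changes $E_\ell$ by at most $Br^3K'\theta$ in total.

\emph{The other errors.} Freezing $i$ changes $E_\ell$ by at most $B\theta d_{\ell,i}$, for a total of at most $BrK'\theta$. When $\ell$ first becomes inactive, the functions $\Psi_C$ with an unfrozen coordinate have $\W'_\ell$-weight at most $\theta$. So the final value $F_\ell(x)$ is within $\theta$ of the value of $E_\ell$ at that moment.
\end{proof}

To apply this lemma, we replace a local rule by smooth functions that certify a label.

\begin{lemma}\label{lem:smooth}
Suppose a local rule has ratio $\alpha$, and let $\eps\in(0,1)$ and $\eta=\eps/(2qw)$. There are efficiently computable functions $\psi_a(\mu;\cdot):\R^{q+1}\to[0,1]$, for $a\in[q]$ and $\mu\in\Delta_q$, such that:
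\begin{enumerate}
\item they are $C^3$, with derivatives up to order $3$ bounded uniformly in $\mu$;
\item at each point, at most one of $\psi_1(\mu;\cdot),\dots,\psi_q(\mu;\cdot)$ is nonzero;
\item for all $\nu$ and $\mathbf a$, if $G_1,\dots,G_w$ are fresh independent standard normals, then
\[ \E\prod_i\psi_{a_i}(\mu_i;\xi_i,G_i)\ge\max\{\eta^w,\ (1-\eps)\alpha\,\nu(\mathbf a)\}. \]
\end{enumerate}
\end{lemma}

\begin{proof}
The rule $P$ is uniformly continuous on compact sets, and always $\E|\xi_i|^2\le1$. So there is a map $\widetilde P$ into $\Delta_q$ with $\E|P_a(\mu_i,\xi_i)-\widetilde P_a(\mu_i,\xi_i)|\le\eta^w/w$ for all $a$ and $\mu_i$, of the following form. It is a finite combination of rational points of $\Delta_q$, whose coefficients form a $C^3$ piecewise polynomial partition of unity that is constant for large $|\xi|$. This finite object is built into the algorithm.

Let $s_a=\sum_{b\le a}\big((1-2q\eta)\widetilde P_b+2\eta\big)$, so that $s_0=0$ and $s_q=1$. Let $\Phi$ be the normal distribution function. Let $\chi:\R\to[0,1]$ be a $C^3$ spline equal to $0$ on $(-\infty,0]$ and to $1$ on $[\eta/2,\infty)$. Define
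\[ \psi_a(\mu;\xi,G)=\chi\big(\Phi(G)-s_{a-1}\big)\,\chi\big(s_a-\Phi(G)\big). \]
The first two properties are immediate. As $\Phi(G)$ is uniform on $[0,1]$, we have $\E_G\psi_a\ge(1-\eps/w)\widetilde P_a+\eta$. So the expectation in the third property is at least $(1-\eps)\E\prod_i\widetilde P_{a_i}+\eta^w$. Finally, $\E\prod_i\widetilde P_{a_i}\ge\max\{0,\alpha\nu(\mathbf a)-\eta^w\}$.
\end{proof}

\subsection{The Algorithm}

Take $\eta$ and $\psi$ from Lemma~\ref{lem:smooth}. Let $K=\eta^{-w}$, $K'=2(w+1)K$ and $r=w(q+1)$. Let $B$ bound the derivatives up to order $3$ of any product of at most $w$ functions $\psi_a$ in disjoint arguments. Put $\theta=\eps/(1+2Br^3K')$ and $\delta=\theta^3/8$. None of these constants depends on $k$.

For each $\rho$ listed by Lemma~\ref{lem:branch}, do the following.
\begin{enumerate}
\item Run the search of Lemma~\ref{lem:sdp}. If it finds no solution, go on to the next $\rho$.
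\item Give each free variable $v$ a block $x_v\in\R^{q+1}$ of coordinates. Let $\Sigma_0$ be the direct sum of $\Gamma$, restricted to the free variables, and an identity matrix on the last coordinates of the blocks. For a live term $C$, let $\Psi_C(x)$ be the product of $\psi_a(\mu_v;x_v)$ over its literals $(v=a)$ with $v$ free.
\item Compute $x$ by Lemma~\ref{lem:walk}. Extend $\rho$ to $f$ by giving each free $v$ the label $a$ with $\psi_a(\mu_v;x_v)>0$, or any label if there is none.
\end{enumerate}
Among the assignments found, output one maximizing $\min_\ell\val(f,\W_\ell)$.

\subsection{Putting everything together}

\begin{proof}[Proof of Theorem~\ref{thm:transfer}]
The running time is $2^{O(k)}\poly(N)$. Consider a listed $\rho$ that $f^\star$ extends. Step 1 succeeds for this $\rho$. Lemma~\ref{lem:sdp} and the bound $d_v\le2\delta=\theta^3/4$ show that $\Sigma_0$ satisfies the hypothesis of Lemma~\ref{lem:walk}.

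A live term with $\Psi_C(x)>0$ is satisfied by $f$. Hence $\val(f,\W_\ell)\ge F_\ell(x)\ge\E F_\ell-\eps$. Apply Lemma~\ref{lem:smooth} to the local distribution on the variables of a live term $C$. Omitting the factors of assigned variables only increases the product, so $\E\Psi_C\ge\max\{\eta^w,(1-\eps)\alpha z_C\}$. If $\ell$ is rich, this gives $\E F_\ell\ge K\eta^w=1$. If $\ell$ is complete, then \eqref{eq:obj} gives $\E F_\ell\ge(1-\eps)^2\alpha$. Since $\alpha\le1$, every instance has value at least $\alpha-3\eps$. Rescaling $\eps$ finishes the proof.
\end{proof}

\section{Local rules for every alphabet and arity}\label{sec:alphabet}

In this section we put $y_b=q\mu_b$ and use Trevisan's distribution $\pi_b=(w-1+y_b)/(qw)$. When $\nu$ and $\mathbf a$ are fixed, we write $z=\nu(\mathbf a)$. A subscript $(i,b)$ refers to label $b$ of the marginal $\mu_i$, and for the scalars $y,\pi,c$ and the indicators we abbreviate $(i,a_i)$ to $i$.

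\begin{lemma}\label{lem:alphabet}
For all $q,w\ge2$, some local rule has ratio $\frac1{56}w(w-1)\log(1+q/w^2)\,q^{1-w}$.
\end{lemma}

\begin{proof}
Let $\sigma^2=\frac12\log(1+q/w^2)$ and $c_b=\sigma\sqrt q/(1+y_b)$. Define
\[ P_b(\mu,\xi)=\frac{\pi_b}{Z}\exp\Big(c_b\xi_b-\tfrac12c_b^2\mu_b(1-\mu_b)\Big), \]
where $Z$ normalizes the sum to $1$. We will use the bounds
\begin{equation}\label{eq:facts}
c_b\le\sigma\sqrt q,\qquad \max\{c_b\mu_b,\,c_b\pi_b\}\le\frac\sigma{\sqrt q},\qquad 2\sigma^2e^{\sigma^2}\le e^{2\sigma^2}-1=\frac q{w^2}.
\end{equation}

\emph{The shift.} Fix $\nu$ and $\mathbf a$ with $z>0$, and let $\one_{\mathbf a}$ be the indicator of the point $\mathbf a$. Put $X=z\sum_{i<j}c_ic_j$ and $\lambda=\log(1+X)/X\in(0,1)$. Define functions on $[q]^w$ by
\[ U=\sum_ic_i\one_i,\qquad M=\max_ic_i\one_i,\qquad T=M+\lambda(U-M)\one_{\mathbf a}. \]
Then $0\le M\le T\le U$ and $\E_\nu U\le w\sigma/\sqrt q$. For positive $F$ and $u\in H$, Jensen's inequality applied to $\E F(g)=\E[F(g+u)e^{-\langle u,g\rangle-|u|^2/2}]$ gives $\log\E F(g)\ge\E\log F(g+u)-|u|^2/2$. Take $u=T-\E_\nu T$, and let $Z_i$ be the normalizer of variable $i$. We obtain
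\begin{equation}\label{eq:jensen}
\log\E\prod_iP_{a_i}\ge\sum_i\log\pi_i+\Big[\Cov_\nu(T,U)-\tfrac12\Var_\nu T-\tfrac12\sum_ic_i^2\E_\nu\one_i\Big]-\sum_i\log\E Z_i(g+u).
\end{equation}

\emph{The bracket.} Pointwise, $tU-t^2/2-\frac12\sum_ic_i^2\one_i$ is concave in $t$. It is nonnegative at $t=M$, and equals $\sum_{i<j}c_ic_j\one_i\one_j$ at $t=U$. So its mean at $t=T$ is at least $\lambda X$. Centering subtracts $\E_\nu T\,\E_\nu U-\frac12(\E_\nu T)^2\le\frac12(\E_\nu U)^2\le\frac14$. The bracket is therefore at least $\log(1+X)-\frac14$.

\emph{The normalizers.} We have $\E Z_i(g+u)=\sum_b\pi_{i,b}\exp(c_{i,b}\Cov_\nu(T,\one_{i,b}))$. Let $s_{i,b}=c_{i,b}\E_\nu[M\one_{i,b}]$ and $X_i=zc_i\sum_{j\ne i}c_j\le X$. The exponent is at most $s_{i,b}$ for $b\ne a_i$, and at most $s_{i,b}+\lambda X_i$ for $b=a_i$. By~\eqref{eq:facts},
\[ s_{i,b}\le\sigma^2,\qquad \sum_b\pi_{i,b}s_{i,b}\le\frac\sigma{\sqrt q}\E_\nu M\le\frac{w\sigma^2}q,\qquad \pi_iX_i\le\frac\sigma{\sqrt q}\E_\nu U\le\frac{w\sigma^2}q. \]
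Also $e^{s}\le1+se^{\sigma^2}$ for $0\le s\le\sigma^2$, and $e^{\lambda X_i}=(1+X)^{X_i/X}\le1+X_i$. Hence $\E Z_i(g+u)\le1+2w\sigma^2e^{\sigma^2}/q\le1+1/w$.

Now~\eqref{eq:jensen} gives $\E\prod_iP_{a_i}\ge e^{-5/4}X\prod_i\pi_i$. By AM--GM, $X\ge z\binom w2\sigma^2q\prod_i(1+y_i)^{-2/w}$. By Bernoulli's inequality, $q\pi_i\ge((1+y_i)/2)^{2/w}$. Together these give
\[ \E\prod_iP_{a_i}\ge\frac{e^{-5/4}}4\binom w2\sigma^2q^{1-w}z, \]
and the lemma follows because $16e^{5/4}<56$.
\end{proof}

\begin{lemma}\label{lem:strict}
For all $q,w\ge2$, some local rule has ratio strictly greater than $q^{1-w}$.
\end{lemma}

\begin{proof}
For small $\sigma>0$, let $P_b=\pi_b+\sigma e^{-|\xi|^2}(\xi_b-\frac1q\sum_c\xi_c)$. The perturbation is bounded and odd in $\xi$, and $\sum_c\xi_{i,c}=0$. So, uniformly in $\nu$,
\[ \E\prod_iP_{a_i}-q^{1-w}z=A(\nu)+\sigma^2A'(\nu)+O_{q,w}(\sigma^3), \]
where $A=\prod_i\pi_i-q^{1-w}z$ and
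\[ A'=\sum_{i<j}\E\big[e^{-|\xi_i|^2-|\xi_j|^2}\xi_{i,a_i}\xi_{j,a_j}\big]\prod_{l\ne i,j}\pi_l. \]
Both are continuous in $\nu$. By AM--GM, $q\pi_i\ge y_i^{1/w}\ge(qz)^{1/w}$. Thus $A\ge0$, with equality only if $\mu_{i,a_i}=z=1/q$ for all $i$. In that case the variables $\xi_{i,a_i}$ coincide and have positive variance, so $A'>0$. By compactness, for small enough $\sigma$ the difference above is at least a positive constant for all $\nu$ and $\mathbf a$. Since $z\le1$, the lemma follows.
\end{proof}

\section{The sharp ratio for large arity}\label{sec:arity}

\begin{lemma}\label{lem:arity}
If $q\ge3$ and $w\ge C_0\log q$, some local rule has ratio $D/q^w$. If $q=2$, some local rule has ratio $(w+1-o(1))/2^w$.
\end{lemma}

In this section all implied constants are absolute. Taking $C_0$ large, we may assume that $w$ is large and $(\log D)/w$ is small. We write $\avg$ for an average over $[q]$, and use $h(t)=t-1-\log t\ge0$, which satisfies
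\begin{equation}\label{eq:h}
h(t)\ge\frac{(t-1)^2}{2\max\{1,t\}},\qquad h(e^s)\ge\frac{s^2}{2+|s|},\qquad h(e^s)\ge\frac{s^2}2+\frac{s^3}6.
\end{equation}

\subsection{Preliminaries}

The first lemma bounds the expectation of a product in terms of the masses and barycenters of its factors. It is proved in Appendix~\ref{app:gauss}.

\begin{lemma}\label{lem:gauss}
Let $g$ be a standard Gaussian vector in $H$. Let $p_1,\dots,p_w:H\to(0,1]$ be smooth, with $0\preceq-\nabla^2\log p_i\preceq L_i\preceq\frac12I$ for constant matrices $L_i$. Put $m_i=\E[gp_i(g)]/\E p_i(g)$. Then for every $u\in H$,
\[ \log\E\prod_ip_i(g)\ge\sum_i\Big[\log\E p_i(g)+\langle u,m_i\rangle-\tfrac12|m_i|^2-(u-m_i)^{\mathsf T}L_i(u-m_i)\Big]-\tfrac12|u|^2. \]
\end{lemma}

The second lemma lets us prescribe masses and barycenters.

\begin{lemma}\label{lem:softmax}
Let $\pi\in\Delta_q$ have positive entries, and let $G\sim\mathcal N(0,I_q)$. There are affine functions $l_b$ on $\R^q$, depending continuously on $\pi$, such that the log-concave functions $Q_b=e^{l_b}/\sum_ce^{l_c}$ satisfy
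\[ \E Q_b(G)=\pi_b,\qquad \E[G\,Q_b(G)]=\tfrac12\pi_b(\mathbf e_b-\pi), \]
where $\mathbf e_b$ is the $b$th standard basis vector.
\end{lemma}

\begin{proof}
Let $\gamma=1/\E|G_1-G_2|<0.9$, and $Q^0_b=\pi_b\big(1+\gamma\sum_{c\ne b}\pi_c\,\mathrm{sign}(G_b-G_c)\big)$. These functions sum to $1$, and $Q^0_b\ge\pi_b/10$. They have the required moments, since $\gamma\,\E[G\,\mathrm{sign}(G_b-G_c)]=\frac12(\mathbf e_b-\mathbf e_c)$.

Now minimize $J(l)=\E[\log\sum_be^{l_b(G)}-\sum_bQ^0_b(G)l_b(G)]$ over affine functions with $\sum_bl_b=0$. On this space $J$ is strictly convex. It is coercive, because $J(l)\ge\frac1{10}(\min_b\pi_b)\,\E[\max_bl_b-\min_bl_b]$. So it has a unique minimizer, which is continuous in $\pi$. Adding a common affine function to all $l_b$ does not change $J$. Hence the minimizer is stationary in all directions, which says that $Q_b$ and $Q^0_b$ have the same moments of orders $0$ and $1$.
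\end{proof}

The third lemma is a special case of the contraction of relative entropy in~\cite{CIR}.

\begin{lemma}\label{lem:contract}
Let $Y_1,\dots,Y_q>0$ have average $1$, and put $Y'_b=(q-Y_b)/(q-1)$. Then $\sum_bh(Y'_b)\le\frac1{q-1}\sum_bh(Y_b)$.
\end{lemma}

\begin{proof}
For nonempty $A\subseteq[q]$ and real $s$,
\[ (q-1)\sum_{b\in A}(Y'_b-s)=\sum_{b\notin A}(Y_b-s)+q(|A|-1)(1-s). \]
For $s\ge1$, taking $A=\{b:Y'_b>s\}$ gives $(q-1)\sum_b(Y'_b-s)_+\le\sum_b(Y_b-s)_+$. For $s\le1$, taking $A=\{b:Y'_b<s\}$ gives $(q-1)\sum_b(s-Y'_b)_+\le\sum_b(s-Y_b)_+$. Both are trivial if $A$ is empty. Now use $h(y)=\int_0^1(s-y)_+s^{-2}ds+\int_1^\infty(y-s)_+s^{-2}ds$.
\end{proof}

\subsection{The rule}

Until Section~\ref{sec:small}, we assume that all marginal probabilities are at least $D^{-4}$. Consider one variable, with marginal $\mu$ and indicators $\one_b$. Put
\[ x_b=\sqrt{\mu_b},\qquad S=\sum_bx_b\in[1,\sqrt q],\qquad \zeta_b=\frac{S-x_b}{(q-1)x_b},\qquad s_b=\log\zeta_b,\qquad \beta=\frac{2(q-1)}D. \]
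Then $|s_b|\le2\log D$ and $w\beta=2(1-1/D)$. The labels will have masses
\begin{equation}\label{eq:pi}
\pi_b=\frac{e^{-\beta s_b}}{qZ},\ \ Z=\avg_be^{-\beta s_b}\quad(q\ge3),\qquad\quad \pi_b=\frac12\Big(1-\beta s_b+\frac{4s_b^3}{3w^2}\Big)\quad(q=2).
\end{equation}
For $q=2$ these sum to $1$ because $s_1=-s_2$. Let $\kappa=\pi-(1/q,\dots,1/q)$.

The functions $e_b=\one_b/x_b$ are orthonormal in $L^2(\nu)$. Define
\[ u_b=\sqrt{2/D}\,\Big(Se_b-x_b\sum_ce_c\Big). \]
Each $u_b$ has mean zero, so it lies in $H$, and $\sum_bu_b=0$. Let $U:H\to\R^q$ be given by $(Ug)_b=\langle u_b,g\rangle$. Then $\|U\|^2\le\frac2D(S+\sqrt q)^2\le16/w$. With $Q$ and $G$ as in Lemma~\ref{lem:softmax}, and $G$ independent of $g$, the rule is
\[ p_b(g)=\E_G\,Q_b\big(2Ug+(I-4UU^{\mathsf T})^{1/2}G\big). \]
The matrix $UU^{\mathsf T}$ depends only on $\mu$, and $(Ug)_b=\sqrt{2/D}\,(S\xi_b/x_b-x_b\sum_c\xi_c/x_c)$. So $p_b$ is a continuous function of this variable's own pair $(\mu,\xi)$, as required.

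The argument of $Q_b$ is a standard Gaussian vector, and the conditional mean of $g$ given this vector is $2U^{\mathsf T}$ times it. Since $U^{\mathsf T}\pi=U^{\mathsf T}\kappa$, we get
\[ \E p_b=\pi_b,\qquad \E[gp_b]/\pi_b=u_b-U^{\mathsf T}\kappa. \]
Let $\Sigma=I-4UU^{\mathsf T}\succeq\frac12I$. The function $y\mapsto\log\E Q_b(y+\Sigma^{1/2}G)$ is concave, because convolution preserves log-concavity~\cite{Pre}. Adding $\frac12y^{\mathsf T}\Sigma^{-1}y$ turns it into the logarithm of a Laplace transform, which is convex. Hence $0\preceq-\nabla^2\log p_b\preceq8U^{\mathsf T}U\preceq\frac12I$.

\subsection{Analysis}

Fix $\nu$ and $\mathbf a$ with $z=\nu(\mathbf a)>0$, and let $r=\sqrt{Dz}$. We apply Lemma~\ref{lem:gauss} with
\[ u=\sqrt{2z}\,(\one_{\mathbf a}/z-1). \]
This vector has $|u|^2/2=1-z$, and $\langle u,F\rangle=\sqrt{2z}\,F(\mathbf a)$ for $F\in H$. Let $\Lambda_i$ be $w$ times the $i$th bracket in that lemma, minus $\log(Dz/q^w)+1-z$. Then
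\begin{equation}\label{eq:total}
\log\E\prod_iP_{a_i}\ge\log\frac{Dz}{q^w}+\frac1w\sum_i\Lambda_i.
\end{equation}
We bound each $\Lambda_i$ separately. Drop the index $i$, write $a=a_i$, and set
\[ t=r\zeta_a,\qquad \bar x=\frac{S-x_a}{q-1},\qquad \tau=\sum_{b\ne a}(x_b-\bar x)^2=1-x_a^2-(q-1)\bar x^2,\qquad \tau'=\frac\tau{(S-x_a)^2}. \]
Both $\tau$ and $\tau'$ lie in $[0,1]$. Since $z\le\mu_a$, we have $t\le\sqrt D\,\bar x\le\sqrt{D/(q-1)}\le\sqrt{w+1}$. So by~\eqref{eq:h},
\begin{equation}\label{eq:t}
(t-1)^2=O(\sqrt w)\,h(t).
\end{equation}
Directly from the definitions, for $b\ne a$,
\begin{equation}\label{eq:inner}
\begin{aligned}
\langle u,u_a\rangle&=\beta t,&\qquad |u_a|^2&=\beta(1-\tau),\\
\langle u,u_b\rangle&=-\frac2D\cdot\frac{tx_b}{\bar x},& \langle u_a,u_b\rangle&=\frac2D(qx_ax_b-Sx_a-Sx_b).
\end{aligned}
\end{equation}

Let $\omega=U(u-u_a)$. Substituting $m=u_a-U^{\mathsf T}\kappa$ and $L=8U^{\mathsf T}U$, the bracket becomes $\log\pi_a+\beta t-\frac\beta2(1-\tau)-\Err$, where
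\begin{equation}\label{eq:err}
\Err=\langle\omega,\kappa\rangle+\tfrac12|U^{\mathsf T}\kappa|^2+8|\omega+UU^{\mathsf T}\kappa|^2\le|\omega||\kappa|+16|\omega|^2+O(|\kappa|^2/w).
\end{equation}
Thus $\Lambda=w\log(q\pi_a)+(1-\frac1D)(2t-1+\tau)-2\log r-1+\frac{r^2}D-w\,\Err$. Using $\log t=\log r+s_a$, we rewrite this as
\begin{equation}\label{eq:key}
\Lambda=w\big(\log(q\pi_a)+\beta s_a\big)+\Big(1-\frac1D\Big)\big(2h(t)+\tau\big)+\frac{h(r^2)}D-w\,\Err.
\end{equation}

Next we compute $|\omega|$. By~\eqref{eq:inner}, $\omega_a=\beta(t-1+\tau)$. For $b\ne a$, $\omega_b$ is an affine function of $x_b$ with slope $-\frac2D(t/\bar x+qx_a-S)$. The entries of $\omega$ sum to zero, and $|qx_a-S|\le q-1$. Therefore
\begin{equation}\label{eq:omega}
\begin{aligned}
|\omega|^2&=\frac q{q-1}\omega_a^2+\frac4{D^2}\Big(\frac t{\bar x}+qx_a-S\Big)^2\tau\\
&\le\frac8{w^2}\big[(t-1+\tau)^2+t^2\tau'+\tau\big]=O\Big(\frac{(t-1)^2+\tau+\tau'}{w^2}\Big).
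\end{aligned}
\end{equation}

\subsubsection{Alphabets of size at least three}

Let $Y_b=qx_b/S$, and define $Y'_b$ as in Lemma~\ref{lem:contract}. We measure the distance of $\mu$ from uniform by $\KK=\avg_bh(Y_b)=-\avg_b\log Y_b$. We claim that
\begin{equation}\label{eq:slack}
\Lambda\ge\KK/2.
\end{equation}

We have $\zeta_b=Y'_b/Y_b$. Since $q\ge3$, Lemma~\ref{lem:contract} gives $\avg_bs_b=\KK-\avg_bh(Y'_b)\ge\KK/2$. All $Y_b$ and $Y'_b$ lie in $[D^{-2},D]$, so the second bound in~\eqref{eq:h} gives $\avg_bs_b^2=O(\KK\log D)$. As $|\beta s_b|\le1$, we have $e^{-\beta s_b}\le1-\beta s_b+\beta^2s_b^2$ and $Z\ge1/e$. Consequently
\begin{align*}
w\big(\log(q\pi_a)+\beta s_a\big)&=-w\log Z\ge w(1-Z)\ge\Big(1-\frac1D\Big)\KK-O\Big(\frac{\KK\log D}w\Big),\\
|\kappa|^2&\le\frac1{q^2Z^2}\sum_b(e^{-\beta s_b}-1)^2=O\Big(\frac{\KK\log D}{w^2}\Big).
\end{align*}

If $S-x_a\ge1/4$, then $\tau'\le16\tau$. Otherwise $Y_a>3q/4$, so $\KK\ge h(3q/4)/q\ge h(9/4)/3>1/7$. In both cases $\tau'\le16\tau+7\KK$. Now \eqref{eq:t}, \eqref{eq:err} and~\eqref{eq:omega} give
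\[ w\,\Err\le O\big(w|\omega|^2+w|\kappa|^2\big)=O\Big(\frac{h(t)}{\sqrt w}+\frac\tau w+\frac{\KK\log D}w\Big). \]
For large $C_0$, each of these errors is a small fraction of a nonnegative term in~\eqref{eq:key}. This proves~\eqref{eq:slack}.

\subsubsection{The Boolean case}

For $q=2$ we claim that, uniformly in $\nu$ and $\mathbf a$,
\begin{equation}\label{eq:bool}
\Lambda\ge-o(1/w).
\end{equation}
Here $D=w+1$ and $\tau=\tau'=0$. Write $s=s_a=O(\log w)$. We have $|\kappa|=O((\log w)/w)$ and $|\omega|=O(|t-1|/w)$. Also $|t-1|(\log w)/w\le w^{-2/3}(t-1)^2+w^{-4/3}\log^2w$. So \eqref{eq:t} and~\eqref{eq:err} give $w\,\Err\le\frac12h(t)+o(1/w)$. Expanding $\log(2\pi_a)$ from~\eqref{eq:pi} to second order, we get from~\eqref{eq:key} that
\[ \Lambda\ge h(t)+\frac{h(r^2)}D-\frac1w\Big(2s^2-\frac43s^3\Big)-o(1/w). \]
If $|\log t|\ge w^{-1/3}$, then $h(t)=\Omega(w^{-2/3})$, which outweighs the last two terms. Otherwise $\log r^2=-2s+O(w^{-1/3})$, and the third bound in~\eqref{eq:h} gives $h(r^2)\ge2s^2-\frac43s^3-o(1)$. This proves~\eqref{eq:bool}.

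\subsubsection{Putting everything together}\label{sec:small}

\begin{proof}[Proof of Lemma~\ref{lem:arity}]
It remains to allow arbitrary marginals. Let $\eta_i$ be the least nonnegative number such that all entries of $\mu'_i=(1-\eta_i)\mu_i+\eta_i(1/q,\dots,1/q)$ are at least $D^{-4}$. It is continuous in $\mu_i$, and $\eta_i\le qD^{-4}\le D^{-3}$. Obtain $\nu'$ from $\nu$ by independently resampling coordinate $i$ uniformly with probability $\eta_i$. Then $\nu'$ has marginals $\mu'_i$, and $\nu'(\mathbf a)\ge\nu(\mathbf a)\prod_i(1-\eta_i)$.

Each variable can simulate its part of the Gaussian vector for $\nu'$. It adds to $(1-\eta_i)\xi_i$ an independent Gaussian vector of covariance $\Gamma(\mu'_i)-(1-\eta_i)^2\Gamma(\mu_i)$, where $\Gamma(\mu)=\mathrm{diag}(\mu)-\mu\mu^{\mathsf T}$. This matrix is positive semidefinite by the law of total variance. Applying the rule above to the result, and averaging over the added noise, defines a local rule on all of $\Delta_q$. By~\eqref{eq:total} for $\nu'$, whenever $\nu(\mathbf a)>0$,
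\[ \log\E\prod_iP_{a_i}\ge\log\frac{D\,\nu(\mathbf a)}{q^w}+\sum_i\Big(\frac{\Lambda_i}w+\log(1-\eta_i)\Big). \]

For $q=2$, the sum is at least $-o(1/w)$ by~\eqref{eq:bool}, which gives the ratio $(w+1-o(1))/2^w$.

For $q\ge3$, every summand is nonnegative. If $\eta_i=0$, this follows at once from~\eqref{eq:slack}. If $\eta_i>0$, some entry of $\mu'_i$ equals $D^{-4}$. Then some $Y_b\le qD^{-2}\le1/D$, so $\KK\ge h(1/D)/q\ge1/q$. Hence $\Lambda_i/w\ge1/(2qw)\ge1/(4D)\ge-\log(1-\eta_i)$.
\end{proof}

\begin{thebibliography}{BKK{$^+$}18}\small

\bibitem[ABG{$^+$}18]{ABG} S. Abbasi-Zadeh, N. Bansal, G. Guruganesh, A. Nikolov, R. Schwartz and M. Singh. Sticky Brownian rounding and its applications to constraint satisfaction problems. arXiv:1812.07769.

\bibitem[Ant26]{Ant} Anthropic. A $2^{o(n)}$ time algorithm for 3-SAT. Preprint, October 2026.

\bibitem[Bak26]{Bak} A. Bakshi. On the approximability of Boolean Max-$k$-CSP. arXiv:2608.05331.

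\bibitem[BF81]{BF} J. Beck and T. Fiala. ``Integer-making'' theorems. \emph{Discrete Appl. Math.} 3, 1981.

\bibitem[BK20]{BK} A. Bhangale and S. Khot. Simultaneous Max-Cut is harder to approximate than Max-Cut. \emph{CCC}, 2020.

\bibitem[BKK{$^+$}18]{BKKST} A. Bhangale, S. Khot, S. Kopparty, S. Sachdeva and D. Thiruvenkatachari. Near-optimal approximation algorithm for simultaneous Max-Cut. \emph{SODA}, 2018.

\bibitem[BKS15]{BKS} A. Bhangale, S. Kopparty and S. Sachdeva. Simultaneous approximation of constraint satisfaction problems. \emph{ICALP}, 2015. arXiv:1407.7759.

\bibitem[BRS11]{BRS} B. Barak, P. Raghavendra and D. Steurer. Rounding semidefinite programming hierarchies via global correlation. \emph{FOCS}, 2011.

\bibitem[Cha16]{Chan} S. O. Chan. Approximation resistance from pairwise-independent subgroups. \emph{J. ACM} 63(3), 2016.

\bibitem[CIR{$^+$}93]{CIR} J. E. Cohen, Y. Iwasa, Gh. Rautu, M. B. Ruskai, E. Seneta and Gh. Zbaganu. Relative entropy under mappings by stochastic matrices. \emph{Linear Algebra Appl.} 179, 1993.

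\bibitem[CMM09]{CMM} M. Charikar, K. Makarychev and Y. Makarychev. Near-optimal algorithms for maximum constraint satisfaction problems. \emph{ACM Trans. Algorithms} 5(3), 2009.

\bibitem[DM13]{DM} A. De and E. Mossel. Explicit optimal hardness via Gaussian stability results. \emph{ACM Trans. Comput. Theory} 5(4), 2013.

\bibitem[Eld13]{Eld} R. Eldan. Thin shell implies spectral gap up to polylog via a stochastic localization scheme. \emph{Geom. Funct. Anal.} 23, 2013.

\bibitem[GRW11]{GRW} C. Gla{\ss}er, C. Reitwie{\ss}ner and M. Witek. Applications of discrepancy theory in multiobjective approximation. \emph{FSTTCS}, 2011.

\bibitem[GS12]{GS12} V. Guruswami and A. K. Sinop. Faster SDP hierarchy solvers for local rounding algorithms. \emph{FOCS}, 2012.

\bibitem[GS26]{GS26} M. Goswami and A. Srinivasan. On diverse solutions to Max-$k$-CSP and bounded degree $k$-SAT. arXiv:2609.33156.

\bibitem[KKT16]{KKT} G. Kindler, A. Kolla and L. Trevisan. Approximation of non-Boolean 2CSP. \emph{SODA}, 2016.

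\bibitem[KS15]{KS} S. Khot and R. Saket. Approximating CSPs using LP relaxation. \emph{ICALP}, 2015.

\bibitem[LM15]{LM} S. Lovett and R. Meka. Constructive discrepancy minimization by walking on the edges. \emph{SIAM J. Comput.} 44(5), 2015.

\bibitem[Mak26]{Mak} Y. Makarychev. Sharp analysis of Gaussian rounding for Boolean Max $k$-CSP. arXiv:2608.07800.

\bibitem[MM14]{MM} K. Makarychev and Y. Makarychev. Approximation algorithm for non-Boolean Max-$k$-CSP. \emph{Theory Comput.} 10(13), 2014.

\bibitem[MNT22]{MNT} P. Manurangsi, P. Nakkiran and L. Trevisan. Near-optimal NP-hardness of approximating Max $k$-CSP$_R$. \emph{Theory Comput.} 18(3), 2022.

\bibitem[Mul26]{Mul} A. Mulgund. Stochastic domination of Gaussian maxima: a resolution of the Weak Simplex Conjecture. arXiv:2607.14087.

\bibitem[NT25]{NT} S. Nakamura and H. Tsuji. The Gaussian correlation inequality for centered convex sets and the case of equality. arXiv:2504.04337.

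\bibitem[Ope26]{OAI} OpenAI. The Exponential Time Hypothesis is false. Preprint, October 2026.

\bibitem[Pr\'e73]{Pre} A. Pr\'ekopa. On logarithmic concave measures and functions. \emph{Acta Sci. Math. (Szeged)} 34, 1973.

\bibitem[Roy14]{Roy} T. Royen. A simple proof of the Gaussian correlation conjecture extended to some multivariate gamma distributions. \emph{Far East J. Theor. Stat.} 48, 2014.

\bibitem[RT12]{RT} P. Raghavendra and N. Tan. Approximating CSPs with global cardinality constraints using SDP hierarchies. \emph{SODA}, 2012.

\bibitem[Tre98]{Tre} L. Trevisan. Parallel approximation algorithms by positive linear programming. \emph{Algorithmica} 21(1), 1998.

\bibitem[Vai96]{Vai} P. M. Vaidya. A new algorithm for minimizing convex functions over convex sets. \emph{Math. Program.} 73, 1996.

\end{thebibliography}

\appendix

\section{The Gaussian inequality}\label{app:gauss}

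\begin{proof}[Proof of Lemma~\ref{lem:gauss}]
For $t\in[0,1]$ let $\phi_i(t,y)=\log\E p_i(y+\sqrt t\,g)\le0$. For $t>0$ it satisfies $\partial_t\phi_i=\frac12(\Delta\phi_i+|\nabla\phi_i|^2)$. The matrix $B_i=-\nabla^2\phi_i$ satisfies $0\preceq B_i\preceq L_i$. The lower bound holds because convolution preserves log-concavity~\cite{Pre}. The upper bound holds because $y\mapsto e^{y^{\mathsf T}L_iy/2}p_i(y+c)$ is log-convex for every $c$, and mixtures of log-convex functions are log-convex.

For $t\in(0,1]$ define
\[ G_i(t,u)=\min_y\Big\{\phi_i(t,y)+\frac{|u-y|^2}{2t}\Big\},\qquad T(t,x)=\max_u\Big\{\sum_iG_i(t,u)-\frac{|u-x|^2}{2t}\Big\}. \]
The first problem is strongly convex. Its minimizer solves $u=y+t\nabla\phi_i(t,y)$, and is smooth in $(t,u)$ by the implicit function theorem. Differentiating, with $\phi_i$ and $B_i$ evaluated at the minimizer, we get $\nabla G_i=\nabla\phi_i$ and
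\[ A_i:=-\nabla^2G_i=B_i(I-tB_i)^{-1}\succeq0,\qquad \partial_tG_i=-\tfrac12\tr B_i=-\tfrac12\tr\big(A_i(I+tA_i)^{-1}\big). \]
So the second problem is strongly concave. With $A=\sum_iA_i$ evaluated at its maximizer, the same calculation gives
\[ -\nabla^2T=A(I+tA)^{-1},\qquad \partial_tT=\sum_i\partial_tG_i+\tfrac12|\nabla T|^2. \]
Since $(I+tA)^{-1}\preceq(I+tA_i)^{-1}$, we have $\tr(A(I+tA)^{-1})\le\sum_i\tr(A_i(I+tA_i)^{-1})$. Hence $\partial_tT\le\frac12(\Delta T+|\nabla T|^2)$, that is, $\partial_te^T\le\frac12\Delta e^T$.

The Hessian bound gives $\phi_i-t|\nabla\phi_i|^2\le G_i\le\phi_i$. Thus $T\le0$, and by concavity of the $\phi_i$,
\[ -t\sum_i|\nabla\phi_i|^2\le T-\sum_i\phi_i\le\frac t2\Big|\sum_i\nabla\phi_i\Big|^2. \]
So $e^T$ is bounded, and tends to $\prod_ip_i$ locally uniformly as $t\to0$. The maximum principle for bounded subsolutions of the heat equation now gives, for every $u$,
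\[ \log\E\prod_ip_i(g)\ge T(1,0)\ge\sum_iG_i(1,u)-\tfrac12|u|^2. \]

Finally, $\nabla\phi_i(1,0)=m_i$, so $\phi_i(1,y)\ge\log\E p_i+\langle m_i,y\rangle-\frac12y^{\mathsf T}L_iy$. Minimizing the resulting quadratic gives
\[ G_i(1,u)\ge\log\E p_i+\tfrac12|u|^2-\tfrac12(u-m_i)^{\mathsf T}(I-L_i)^{-1}(u-m_i). \]
The lemma follows from $(I-L_i)^{-1}\preceq I+2L_i$.
\end{proof}

\section{Matching hardness results}\label{app:hard}

We use three known results about a single instance of \csp. They apply to every $k$, by repeating the instance.
\begin{itemize}
\item[(H1)] Let $w\ge3$, let $\mathbb G$ be an abelian group of order $q$, and let $\mathcal C$ be a proper subgroup of $\mathbb G^w$ whose projection to every pair of coordinates is onto. Then every ratio above $|\mathcal C|/q^w$ is NP-hard~\cite{Chan}.
\item[(H2)] For $w\ge q$, a ratio $O(w/q^{w-1})$ is NP-hard~\cite{Chan}; see also~\cite{MM}.
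\item[(H3)] A ratio $2^{O(w)}\log(wq)/q^{w-1}$ is NP-hard. This is implicit in~\cite{KS}, as recorded in~\cite{MNT}.
\end{itemize}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
If $w<C_0\log q$ and $q$ is large enough, Theorem~\ref{thm:main}(3) gives a ratio of at least $wq/q^w\ge D/q^w$. With Theorem~\ref{thm:main}(1), this covers all but finitely many pairs with $q\ge3$. Together with Theorem~\ref{thm:main}(2) and (4), it shows that $\alpha(q,w)=\Omega(w/q^{w-1})$ for all pairs. The stated general bound then follows from Theorem~\ref{thm:main}(3).

For part 1, choose one nonzero vector from each of the $w$ lines through the origin in $\mathbb F_q^j$. Let $\mathcal C$ consist of the evaluations of linear forms at these vectors. Any two of the vectors are linearly independent and $|\mathcal C|=q^j=D$, so (H1) gives the matching hardness.

For part 2, use (H2) if $w\ge q$. If $q$ is a prime power and $\max\{3,\sqrt q\}\le w\le q$, take $w$ of the lines in $\mathbb F_q^2$. Then (H1) gives hardness above $q^2/q^w$, while $w^2\log(1+q/w^2)\ge q\log2$. The remaining cases have $w=2$ and $q\le4$, and are trivial. Part 3 follows from (H3).
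\end{proof}

\section{Numerical precision}\label{app:prec}

All constants in Section~\ref{sec:alg} can be taken rational. Lemma~\ref{lem:branch} uses only rational linear programming.

In Lemma~\ref{lem:sdp}, follow the branch determined by comparing $X(f^\star)$ with $\pm\sqrt\lambda/2$. Along it, $f^\star$ satisfies every cut with slack at least $1/100$, and satisfies~\eqref{eq:obj} with slack at least $\eps$. The uniform distribution on assignments gives a relative interior point of the set of SDP solutions. Mixing a little of it into $f^\star$ shows that each node on this branch contains a ball of radius $2^{-\poly(N)}$ in the affine hull of that set. The ellipsoid method therefore finds a feasible rational near-maximizer at these nodes. Nodes at which it fails are discarded. The gap between the tests $\widehat\Gamma\preceq2I$ and $\lambda\ge1$, and the strict inequalities in the proof, allow the cuts to be rounded to polynomially many bits.

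The walk in Lemma~\ref{lem:walk} has polynomially many steps, so an inverse-polynomial error per step is harmless. We store $\Sigma$ as a product $JJ^{\mathsf T}$ and round $x$ and $J$ after each step, which keeps $\Sigma$ positive semidefinite. The count $4m-1>m$ leaves room for these errors and for approximate eigenvectors. Each gradient is a sum of Gaussian integrals of bounded Lipschitz functions in dimension at most $r$, so a grid of polynomial size computes it to inverse-polynomial accuracy. Finally, when reading off labels we may treat values of $\psi_a$ below $\eps/K'$ as zero, at a further cost of at most $\eps$ in each instance.

\end{document}
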